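\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\w}{\omega}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{mylem}{Lemma}
\newtheorem{mythm}{Theorem}
\newtheorem{mydef}{Definition}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\theoremstyle{definition}
\newtheorem*{myrmk}{Remark}
\title[The Optimal Level of Distribution for Thin Hypotenuses]{The Optimal Level of Distribution for Hypotenuses in Thin Orbits of Pythagorean Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\G\leq SL(2,\Z)$ be finitely generated, without parabolic elements, and of critical exponent $\delta$. An orbit of Pythagorean triples under $\G$ has about $N^\delta$ hypotenuses up to $N$. We prove that once $\delta$ exceeds an absolute constant $\delta_0<1$, these hypotenuses have level of distribution $N^{\delta-\epsilon}$ for every $\epsilon>0$. This is the full Elliott--Halberstam range for the problem, and it cannot be enlarged. The exponent in the literature is $5/16$.
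\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{The Affine Sieve}
Suppose that a polynomial $f$ takes integer values on an orbit $\Or$ of a group of integer matrices. The affine sieve \cite{BGS10,SS13} shows in great generality that $f$ has at most $R$ prime factors on a Zariski dense subset of $\Or$. The least such $R$ is the \emph{saturation number} $R_0(\Or,f)$. The arithmetic input to the sieve is a level of distribution, and finding the true level has become a problem in its own right \cite{K14}. Its test case has been the hypotenuse on a thin orbit of Pythagorean triples.

We parametrize triples by $(x,y,z)=(d^2-c^2,2cd,c^2+d^2)$, so that the row vector $w=(c,d)$ has hypotenuse $z=|w|^2$. Throughout, $\G\leq SL(2,\Z)$ is finitely generated and has no parabolic elements, $x_0\in\Z^2$ is primitive, and $\Or=x_0\G$. The \emph{critical exponent} $\delta<1$ is the abscissa of convergence of $\sum_{\g\in\G}\|\g\|^{-2s}$. Put
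\[
|\mathcal A_q|=\#\{w\in\Or:\ |w|^2\leq N,\ |w|^2\equiv0\ (q)\},\qquad \chi=|\mathcal A_1|.
\]
For $\delta>1/2$, Kontorovich and Oh \cite{KO12} showed that
\begin{equation}\label{count}
\chi=c_{\Or}N^\delta+O(N^{\delta-\eta})
\end{equation}
with $c_\Or,\eta>0$. Let $\beta(q)$ be the proportion of the classes in $\Or$ mod $q$ whose hypotenuse is $0$ mod $q$. For large primes, $\beta(p)$ is $2/(p+1)$ if $p\equiv1\ (4)$ and is $0$ otherwise.

\begin{mydef}
A number $\alpha$ is an exponent of distribution if, for some $\eta>0$,
\[
\sum_{q\leq N^\alpha}\bigl||\mathcal A_q|-\beta(q)\chi\bigr|\ll\chi^{1-\eta}.
\]
\end{mydef}

The earlier results concern squarefree $q$ and suitably weighted versions of $|\mathcal A_q|$, and each assumes $\delta>\delta_0(\epsilon)$. The spectral gap alone gives the following.

\begin{mythm}[Kontorovich \cite{K09}, Kontorovich--Oh \cite{KO12}; see also \cite{HK15}]
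The exponent $1/12-\epsilon$ is admissible.
\end{mythm}

Bourgain and Kontorovich observed that even an optimal gap would take that method only to $1/4$. They called anything larger the Elliott--Halberstam range, and entered it using bilinear forms and dispersion.

\begin{mythm}[Bourgain--Kontorovich \cite{BK15}]
The exponent $7/24-\epsilon$ is admissible.
\end{mythm}

Ehrman then sharpened their analysis of the incomplete sums.

\begin{mythm}[Ehrman \cite{E16}]
The exponent $5/16-\epsilon$ is admissible.
\end{mythm}

The last two results give $R_0\leq4$. Our main theorem covers the whole range.

\begin{mythm}\label{main}
There is an absolute constant $\delta_0<1$ such that, if $\delta>\delta_0$, then for every $\epsilon>0$ there is $\eta>0$ with
\[
\sum_{q\leq N^{\delta-\epsilon}}\bigl||\mathcal A_q|-\beta(q)\chi\bigr|\ll N^{\delta-\eta}.
\]
\end{mythm}

\begin{myrmk}
No exponent $\alpha>\delta$ is admissible. Indeed only $N^{\delta+o(1)}$ primes divide one of our hypotenuses, so the primes in $(N^\alpha/2,N^\alpha]$ contribute $\gg\chi/\log N$. Note also that $\delta_0$ does not depend on $\epsilon$, that the count is unweighted, and that all moduli are allowed. We have not computed $\delta_0$; the proof gives a value very close to $1$.
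\end{myrmk}

\begin{mycor}\label{cor}
Let $\delta>\delta_0$ and $\epsilon>0$.
\begin{enumerate}
\item[(a)] For all but $O(P^{1-\eta})$ primes $p\equiv1\ (4)$ in $(P,2P]$, the least hypotenuse of $\Or$ divisible by $p$ lies between $p^{1/\delta-\epsilon}$ and $p^{1/\delta+\epsilon}$.
\item[(b)] If for every $q$ some hypotenuse of $\Or$ is coprime to $q$, then $R_0(\Or,z)\leq2$.
\end{enumerate}
\end{mycor}

The proof plays two factorizations of a point $w\in\Or$ against each other. One is $w=nm$ in $\Z[i]$, where $|m|^2$ is the modulus. The other is $w=v\g$, obtained by cutting the continued fraction of $w$. We average out the continued fraction one block at a time, and bound the resulting errors in three ways.
\begin{itemize}
\item When one of $m,n$ is somewhat smaller than the other, we use a bipartite graph whose codegrees are controlled by the divisor function.
\item When they have nearly the same size, we use a power saving in the Gowers $U^3$ norm.
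\item For moduli near $N^\delta$, we can no longer afford to compare $\Or$ with all of $\Z^2$. Here we show that $\Or$ meets its rotation by a Gaussian rational of large height about as rarely as independence predicts (Theorem \ref{inter}).
\end{itemize}

Several of the ideas are borrowed. The use of $w=v\g$ as a bilinear structure comes from \cite{BK10,BK15}. Moving an integer matrix through a continued fraction is Raney's algorithm \cite{R73}. Switching to the complementary divisor is classical, and related bilinear forms over $\Z[i]$ appear in \cite{DFI95,FI97}. Spiegelhofer \cite{Sp20} used Gowers norms to find the level of distribution of the Thue--Morse sequence. Other debts are noted where they occur.

\subsection*{Notation}
We put $\kappa=1-\delta$ and assume $\kappa<1/20$. The letters $c,C$ denote small and large positive \emph{absolute} constants, which may change from one occurrence to the next. Implied constants, $B$ and $\eta$ may depend on $\G$, $x_0$ and $\epsilon$.

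We identify $\Z^2$ with $\Z[i]$, and a Gaussian integer with the matrix of multiplication by it. A vector or matrix is primitive if its entries are coprime. We write $e(x)=e^{2\pi ix}$, $\hat a(\xi)=\sum_va(v)e(-v\xi)$ for a column $\xi\in(\R/\Z)^2$, and $\Delta_ya(v)=a(v)\overline{a(v+y)}$. On tori, $\|\cdot\|$ is the distance to zero. The mean value of a function $\psi$ on $\Z^2$ is $\langle\psi\rangle$.

\section{Background}
\subsection*{Coding the Orbit}
A \emph{word} is an element of $SL(2,\Z)$ with non-negative entries. Words form the free monoid on $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and its transpose. Let $\CC$ be the open positive quadrant. Each primitive $w\in\CC$ equals $(1,1)\w$ for a unique word $\w$, and $w$ lies in the cone $\CC\g$ exactly when $\g$ is a suffix of $\w$.

Let $\Omega$ be the set of all subwords of the words of points of $\Or\cap\CC$. A \emph{type} is a nonempty set $\Or\g^{-1}\cap\CC$ with $\g$ a word.

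\begin{mylem}\label{code}
There are finitely many types, and runs of equal letters in words of $\Omega$ have bounded length. The set $\Omega$ has $O(G^{2\delta})$ elements of norm at most $G$. For $\g\in\G$ we have $|x_0\g|\asymp\|\g\|$.
\end{mylem}
\begin{proof}
Fix $g_0\in SL(2,\Z)$ with first row $x_0$, and let $w=x_0\g_0\in\CC$ with $\g_0\in\G$. Either $g_0\g_0$ or $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)g_0\g_0$ is a word $\w'$. It has $w$ as a row, and the word of $w$ as a suffix.

Words are quasi-geodesics in the virtually free group $SL(2,\Z)$, whose finitely generated subgroups are quasi-convex. So all suffixes $\g$ of $\w'$ lie in a fixed finite set of cosets $g\G$. The coset determines $\Or\g^{-1}$, so there are finitely many types. Two suffixes beginning in the same run cannot share a coset, since $\G$ has no parabolic elements. Thus runs are bounded, the rows of $\w'$ have comparable lengths, and $|w|\asymp\|\g_0\|$. The other quadrants are treated by rotating.

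Finally, fix a point in each type. Every $\g\in\Omega$ maps one of these points into a type, and the point and its image determine $\g$. Now apply \eqref{count}.
\end{proof}

Since runs are bounded, $\g\in\Omega$ satisfies $|v\g|\asymp|v|\|\g\|$ on $\CC$, and it multiplies angles in $\CC$ by $\asymp\|\g\|^{-2}$. With finitely many exceptions, its four entries are $\asymp\|\g\|$. An arc of length $G^{-2}$ meets $O(1)$ cones $\CC\g$ with $\g\in\Omega$ and $\|\g\|\asymp G$.

A \emph{family of size $G$} is a set of words of $\Omega$ with norms $\asymp G$ and disjoint cones. For a type $A$, let $\W_G(A)$ consist of the words whose cones meet $A$, which have norm at least $G$, and which have no proper suffix of norm at least $G$. This is a family of size $G$, and its cones contain all points of $A$ except some of length $O(G)$.

\subsection*{Strong and Super Approximation}
By \cite{MVW84}, the closure $\overline\G$ of $\G$ in $SL(2,\hat\Z)$ is open. Let $\G(q)$ be the kernel of reduction mod $q$ on $\G$. We need Gamburd's spectral gap at all levels, so we recall his proof \cite{G02}, which follows Sarnak and Xue \cite{SX91}.

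\begin{myprop}\label{gap}
There is an even integer $\B$ such that $\overline\G$ contains every matrix congruent to $I$ mod $\B$, and such that for every $q$, each $L^2$ eigenfunction on $\G(q)\backslash\HH$ of eigenvalue $s(1-s)$ with $s>9/10$ is $\G(\B)$-invariant.
\end{myprop}
\begin{proof}
We may assume that the eigenfunction generates an irreducible representation $\pi$ of $\overline\G$. This occurs in an irreducible representation of $SL(2,\hat\Z)$ of dimension $O(\dim\pi)$. Replace $q$ by the exact level of the latter. Then $\dim\pi\gg q^{1-o(1)}$ by \cite{NW76}, and it suffices to bound $q$.

The ends of $\G\backslash\HH$ are funnels, and a finite cover of a funnel has Dirichlet spectrum in $[1/4,\infty)$. Apply this to an eigenfunction times a fixed cutoff. It follows that a proportion $\gg1$ of its $L^2$ mass lies above a fixed compact subset of $\G\backslash\HH$.

Integration over discs of area $q^3$ multiplies our eigenfunctions by $\gg q^{3s}$. Bessel's inequality for this kernel, integrated above the compact set, gives
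\[
q^{1+6s-o(1)}\ll q^3\sum_{\g\in\G(q),\ \|\g\|\ll q^3}\frac{q^3}{\|\g\|}\ll q^{6+o(1)}.
\]
Here we used that $SL(2,\Z)$ has $\ll U^{o(1)}(U^2/q^3+U/q+1)$ elements $\g\equiv I\ (q)$ of norm at most $U$, because their traces are $2$ mod $q^2$. Hence $q$ is bounded.
\end{proof}

\subsection*{Counting in Thin Groups}
\begin{mylem}\label{smallmod}
Let $1/2<\theta<\delta$, and suppose that all eigenfunctions on $\G(q)\backslash\HH$ with $s>\theta$ are $\G$-invariant. Let $\psi$ be a function of mean zero on $\G/\G(q)$ with $|\psi|\leq1$, and let $\mathcal K\subset\{|w|\ll V\}$ be convex. Then for small $\iota>0$,
\[
\sum_{\g\in\G}\psi(\g)1_{\mathcal K}(x_0\g)\ll\#\{w\in\Or:\operatorname{dist}(w,\partial\mathcal K)\ll\iota V\}+q^3\iota^{-C}V^{2\theta}.
\]
\end{mylem}
\begin{proof}
Let $F(h)=1_{\mathcal K}(x_0h)1_{\{\|h\|\leq BV\}}$ on $SL(2,\R)$ with $B$ large, and let $\varphi$ be a bump function of mass one and radius $\iota$ at $I$. By Lemma \ref{code}, replacing $1_{\mathcal K}(x_0\g)$ by $\iint\varphi(g)\varphi(g')F(g^{-1}\g g')\,dg\,dg'$ costs the first term. The new sum unfolds to $\int F(h)\langle u_2(\cdot\,h),u_1\rangle\,dh$, where
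\[
u_1(g)=\sum_{\g\in\G(q)}\varphi(\g g),\qquad u_2(g)=\sum_{\g\in\G}\psi(\g)\varphi(\g^{-1}g).
\]
Since $u_2$ is orthogonal to the $\G$-invariant functions, the matrix coefficient is $\ll q^3\iota^{-C}\|h\|^{2\theta-2}$ (see \cite{CHH88}). Integrating over $h$ gives the second term.
\end{proof}

The spectrum of $\G(\B)\backslash\HH$ below $1/4$ is finite, and its bottom eigenvalue is simple \cite{LP82}. So Lemma \ref{smallmod} applies at level $\B$ with some $\theta<\delta$. Together with \eqref{count}, it shows that the $\G(\B)$-orbits in $\Or$ share the mass $\chi$ equally, up to $O(N^{\delta-\eta})$. Also $\beta(q)$ is the average of their local densities. It therefore suffices to prove Theorem \ref{main} for each of them, and \emph{from now on we replace $\G$ by $\G(\B)$}.

Let $\sigma$ be the indicator function of the primitive vectors congruent to $x_0$ mod $\B$, scaled so that $\langle\sigma\rangle=1$. Proposition \ref{gap} and Lemma \ref{smallmod} give
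\begin{equation}\label{equi}
\sum_{w\in\Or\cap\mathcal K}\psi(w)=\langle\sigma\psi\rangle\,|\Or\cap\mathcal K|+O(q^3V^{2-c})
\end{equation}
for every $q$-periodic $\psi$ on $\Z^2$ with $|\psi|\leq1$.

Let $\sigma_D$ be obtained from $\sigma$ by replacing the primitivity condition by $\sum_{d\mid w,\,d\leq D}\mu(d)$. It is a combination of additive characters of order $O(D)$, with coefficients of total size $O(D)$, and
\begin{equation}\label{trunc}
\sum_{0<|w|\ll V}|\sigma(w)-\sigma_D(w)|\ll V^2/D.
\end{equation}

\subsection*{Standard Tools}
Besides the divisor bound, the large sieve and Weil's bound, we use the following facts.
\begin{enumerate}
\item[(T1)] A planar lattice of covolume $q$ has $O(1+V^2/q)$ primitive vectors of length at most $V$. The primitive vectors of $\Z^2$ lying in a coset of a sublattice and in a convex subset of $\{|v|\leq V\}$ are counted by density times area, with uniform error $O(V\log2V)$.
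\item[(T2)] (Vinogradov's lemma; see \cite[Appendix A]{GT08b}.) Let $\rho<1/2$, $\iota\leq\rho^C$ and $U\geq\rho^{-C}$. If $\|n\xi-\zeta\|\leq\iota$ for at least $\rho U$ integers $|n|\leq U$, then $\|q\xi\|\leq\rho^{-C}\iota/U$ for some $1\leq q\leq\rho^{-C}$.
\item[(T3)] If $G\geq\Delta^C$, a coset of a conjugate of $\G_0(\Delta)$ in $SL(2,\Z)$ has $O(G^2/\Delta)$ elements of norm $O(G)$. This follows from Selberg's spectral gap; see \cite{NS10}.
\item[(T4)] (Equidistribution of Hecke points \cite{COU01}.) If $1\leq K\leq\Delta^c$, a ball of radius $1/K$ in a fixed compact subset of $SL(2,\R)$ contains $\ll\Delta^{1+o(1)}K^{-3}$ points $h/\sqrt\Delta$ with $h$ a primitive integer matrix of determinant $\Delta$.
\end{enumerate}

\section{Sieving Preliminaries}
If $w$ is primitive, then $q$ divides $|w|^2$ exactly when $w$ has a Gaussian divisor $m$ with $|m|^2=q$. This divisor is primitive and is unique up to units. The letters $m,m'$ will always denote primitive Gaussian integers.

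Put $T=\sqrt N$ and $A=\Or\cap\CC$. Let $\Upsilon(w)=\Upsilon_0(|w|/T)$, where $\Upsilon_0$ is smooth and supported in $[1/2,2]$. For a function $F$ on $\Z^2$ define
\[
\E(F)=\sum_{Q<|m|^2\leq2Q}\Bigl|\sum_wF(w)\Upsilon(w)\bigl(1_{\{m\mid w\}}-\langle\sigma1_{m\Z[i]}\rangle\bigr)\Bigr|.
\]
All bounds for $\E$ tacitly include a factor $\|\Upsilon_0\|_{C^k}$ with $k=O(1)$. The divisor bound gives
\begin{equation}\label{triv}
\E(F)\ll N^{o(1)}\sum_{|w|\asymp T}|F(w)|.
\end{equation}
We write $L=N/Q$ for the size of the complementary divisor. Our goal is the following.

\begin{mythm}\label{smooth}
If $\delta>\delta_0$ and $1/2\leq Q\leq N^{\delta-\epsilon}$, then $\E(1_A)\ll N^{\delta-\eta}$.
\end{mythm}

\subsection*{Setting up the decomposition}
For a function $a$ on $\CC$ and a function $b$ on a family, put $a*b(v\g)=a(v)b(\g)$ for $v\in\CC$. Outside the cones of the family, put $a*b=0$.

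The construction depends on a power $Y$ of $N$, on integers $0\leq r<s=O(1)$, and on a factorization
\[
T=V_0Y^sG_*,\qquad V_0\geq Y^C,\quad G_*\geq1 .
\]
Put $V_j=V_0Y^j$. Given $w\in A$ with $|w|\asymp T$, remove from the right of its word a block in $\W_{G_*}(A)$. Then remove $s$ further blocks, each in $\W_Y(A')$ for the current type $A'$. This gives $w=v\w_1\cdots\w_s\w_*$ with $|v|\asymp V_0$.

For each $j$, tile $\CC$ by a grid of squares of side $V_j/Y^2$. Let $\mathcal R\subset\{|v|\asymp V_0\}$ be a union of squares of the grid $j=0$ which contains all the $v$ above. A type $A'$ lies in one class mod $\B$, so it has its own function $\sigma^{A'}$. We define functions $\phi_j^{A'}$, $\psi_j^{A'}$ and $e_j^{A'}$ recursively.
\begin{itemize}
\item On each square of $\mathcal R$, let $\phi_0^{A'}$ be the number of points of $A'$ divided by the area, and let it vanish off $\mathcal R$. Put $e_0^{A'}=1_{A'\cap\mathcal R}-\sigma^{A'}\phi_0^{A'}$.
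\item For $j\geq1$, $\w\in\W_Y(A')$ and $v\in\CC$, put $\psi_j^{A'}(v\w)=\phi_{j-1}^{A''}(v)$, where $A''=A'\w^{-1}\cap\CC$. Put $\psi_j^{A'}=0$ elsewhere.
\item Let $\phi_j^{A'}$ be the average of $\psi_j^{A'}$ over each square of grid $j$, and put $e_j^{A'}=\sigma^{A'}(\psi_j^{A'}-\phi_j^{A'})$.
\end{itemize}
These functions are supported on $|v|\asymp V_j$. The $\phi_j$ and $\psi_j$ are step functions on $O(Y^C)$ convex polygons. We now drop the types from the notation.

Since $\sigma^{A'}(v\w)=\sigma^{A''}(v)$, the definitions telescope. On the support of $\Upsilon$ we get
\begin{equation}\label{dec}
1_A=\sigma\Phi+\sum E .
\end{equation}
Here $\Phi$ is a sum of $O(1)$ functions $\phi_r*b_{r+1}*\cdots*b_s*b_*$, and $E$ runs over $O(1)$ functions
\[
E=e_j*b_{j+1}*\cdots*b_s*b_*,\qquad 0\leq j\leq r,
\]
which we call \emph{pieces}. There is one term for each sequence of types, and each $b$ is the indicator function of the blocks leading from one type to the next.

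Call a function \emph{balanced at scale $V$} if it is $O(1)$, is supported on $|v|\ll V$, and has sum $O(V^2/Y)$ over the intersection of any axis-parallel rectangle with any residue class of modulus at most $Y$.

\begin{mylem}\label{bal}
Put $H_j=Y^{2\kappa(2-j)}$.
\begin{enumerate}
\item[(a)] The functions $\phi_j,\psi_j,e_j$ are $\ll\min(1,H_j)$, and their $\ell^1(\Z^2)$ norms are $\ll V_j^{2\delta}$.
\item[(b)] The function $e_j/H_j$ is balanced at scale $V_j$. For $j\geq1$ this remains true if $\sigma$ is omitted, and also if $\psi_j-\phi_j$ is dilated to any other scale $V\geq Y^C$.
\end{enumerate}
\end{mylem}
\begin{proof}
(a) Averaging preserves mass and does not increase the supremum. Since $|\W_Y|\ll Y^{2\delta}$, this gives the bounds $O(1)$ and $O(V_j^{2\delta})$.

Let $\|\phi\|_*=\int\sup_{t>0}\phi(te^{i\theta})\,d\theta$, maximized over types. Each cone contributes $\ll Y^{-2}\|\phi_{j-1}\|_*$ to $\|\psi_j\|_*$, so $\|\psi_j\|_*\ll Y^{-2\kappa}\|\phi_{j-1}\|_*$. Also
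\[
\phi_j(te^{i\theta})\ll Y^2\int_{|\theta'-\theta|\ll Y^{-2}}\sup_{t'}\psi_j(t'e^{i\theta'})\,d\theta',
\]
and this arc meets $O(1)$ cones. Hence $\|\phi_j\|_*\ll\|\psi_j\|_*$ and $\|\phi_j\|_\infty\ll\|\phi_{j-1}\|_*$. By induction $\|\phi_j\|_*\ll Y^{-2\kappa j}$, and the bound $H_j$ follows.

(b) The squares cut by the boundary of a rectangle contribute $O(H_jV_j^2/Y^2)$. On a whole square the main terms cancel, by (T1) and, when $j=0$, by \eqref{equi}. The errors total $O(H_jY^CV_j^{2-c})$, which is acceptable as $V_j\geq Y^C$. The variants are proved in the same way.
\end{proof}

We will write a piece as
\begin{equation}\label{piece}
E=H_j\,a*b,\qquad a=H_j^{-1}e_j*b_{j+1}.
\end{equation}
Then $a=O(1)$ is supported on primitive vectors of length $\asymp V=V_{j+1}$, and $b$ is the indicator function of a family of size $G=T/V\geq G_*$ whose cones meet $A$. We record that
\begin{equation}\label{sizes}
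H_j=V^{-2\kappa}(V_0Y^3)^{2\kappa},\qquad \sum_w|E(w)|^2\ll N^\delta .
\end{equation}

\section{Main Term Analysis}
\begin{myprop}\label{model}
For every $C_1$ there is $c_1>0$ such that, if $G=T/V_r$ satisfies $G^2\leq L^{C_1}$ and if $Y^4\leq L$, then
\[
\E(\sigma\Phi)\ll H_rN^{1+o(1)}\Bigl(Y^{-1}+Y^CL^{-c_1}(1+G^2/Q)^{1/2}\Bigr).
\]
The constant $C$ does not depend on $C_1$.
\end{myprop}
\begin{proof}
Replace $\sigma$ by $\sigma_Y$, and multiply $\phi_r$ by a smooth cutoff which vanishes within $V_r/Y^3$ of the grid lines. By \eqref{trunc} and \eqref{triv} this costs $H_rN^{1+o(1)}/Y$. The function $\Psi=\Phi\Upsilon/H_r$ is now smooth and bounded. Each derivative in $\arg w$ costs $G^2Y^3$, and each derivative in $\log|w|$ costs $Y^3$. So, up to a negligible error,
\[
\Psi(w)=\int_{|\tau|\leq Y^4}\sum_{|k|\leq G^2Y^4}c(k,\tau)|w|^{i\tau}e^{ik\arg w}\,d\tau,\qquad\int\sum_k|c(k,\tau)|^2d\tau\ll1 .
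\]
Write $w=nm$, and insert a fixed smooth cutoff $U(|n|^2/L)$ which equals $1$ on the relevant range. Put $f(n)=U(|n|^2/L)|n|^{i\tau}e^{ik\arg n}$. We claim that for $\zeta$ of order $O(Y)$,
\begin{equation}\label{vdc}
\sum_nf(n)e(n\zeta)=1_{\{\zeta=0\}}\int f+O(Y^CL^{1-c_1}).
\end{equation}
For $|k|\leq L^{1/4}$, compare the sum with the integral on each residue class.

For larger $k$ the integral vanishes. Choose $l\geq2$ with $L^{-3/4}<|k|L^{-l/2}\leq L^{-1/4}$; it is bounded in terms of $C_1$. Along a horizontal line, the $l$-th derivative of the phase $k\arg n+2\pi n\zeta$ has size $\asymp|k|L^{-l/2}|\sin(l\arg n)|$. Discard the $n$ at which the sine is below a small negative power of $L$. On the remaining intervals, van der Corput's $l$-th derivative test \cite[Theorem 5.13]{T86} saves a power of $L$. Partial summation now gives \eqref{vdc}.

Apply \eqref{vdc} to each character in $\sigma_Y(nm)$, after fixing $m$ modulo its order. The error terms then do not depend on $m$. The arguments of the $m$ are $\gg1/Q$ apart, so by Cauchy--Schwarz and the large sieve in $k$ these errors contribute
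\[
\ll Y^CL^{1-c_1}Q^{1/2}(Q+G^2)^{1/2}.
\]
The main terms add up to $\langle\sigma_Y1_{m\Z[i]}\rangle\int\Psi$. Comparing sums with integrals in the variable $v$ on each cone gives $\sum\sigma_Y\Psi=\int\Psi+O(N/Y)$. Finally, with $q=|m|^2$,
\[
\langle(\sigma-\sigma_Y)1_{m\Z[i]}\rangle\ll\sum_{d>Y}\frac{(d,q)}{d^2q}\ll\frac{N^{o(1)}}{YQ}.\qedhere
\]
\end{proof}

\section{Uniformity of the Pieces}
In this section $x\lesssim y$ means $x\ll\rho^{-C}y$, where $\rho$ is the small parameter of the proof at hand.

\subsection*{Linear phases}
\begin{mylem}\label{u2}
If $f$ is balanced at scale $V\geq Y$ and $b$ is the indicator function of a family of size $Y$, then $\|\widehat{f*b}\|_\infty\ll Y^{-c}(VY)^2$. In particular, in the notation \eqref{piece}, $\|\hat a\|_\infty\ll Y^{-c}V^2$.
\end{mylem}
\begin{proof}
Let $\rho$ be a small negative power of $Y$, and suppose that $|\widehat{f*b}(\xi)|\geq\rho(VY)^2$. Then $|\hat f(\g\xi)|\gg\rho V^2$ for $\gg\rho Y^2$ members $\g$ of the family. By the large sieve, the set where $\hat f$ is this large is covered by $O(\rho^{-2})$ balls of radius $1/V$. So $\gtrsim Y^2$ of the $\g\xi$ lie in one ball.

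The first row of $\g$ determines $\g$ up to $O(1)$ choices. Fix either entry of this row and apply (T2) to the other. We get $\|q\xi\|\lesssim1/(VY)$ for some $q\lesssim1$. Thus each $\g\xi$ is within $\lesssim1/V$ of a point of order at most $q$, and partial summation gives $|\hat f(\g\xi)|\lesssim V^2/Y$. This is a contradiction.
\end{proof}

Given $M$ and $1\leq D\leq Y$, put $R=V/\sqrt M$. Let $\mathcal G$ be the set of integer matrices $g$ with $\det g\asymp M$ and $\|g\|\ll D\sqrt M$. Define
\[
\langle g,g'\rangle=R^{-2}\sum_{x\in\Z^2}a(xg)\overline{a(xg')}.
\]
By (T1), this is $O(1)$ whenever $\det g\asymp M$ and $R\geq1$.

\begin{mylem}\label{box}
If $V_0=\sqrt M\geq Y^C$, then every piece satisfies
\[
\sum_{g,g'\in\mathcal G}|\langle g,g'\rangle|^2\ll D^CY^{-c}M^4 .
\]
\end{mylem}
\begin{proof}
We have $R=Y^{j+1}$. Suppose first that $R\leq M^{1/50}$, which includes the case $j=0$. Only primitive $x$ with $|x|\ll DR$ contribute, and we restrict to these. Majorize $1_{\mathcal G}$ by $F(g)=F_0(g/D\sqrt M)$, where $F_0\geq0$ is a Schwartz function whose Fourier transform has bounded support. The sum is then at most
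\[
R^{-4}\sum_{x,x'}|Z(x,x')|^2,\qquad Z(x,x')=\sum_gF(g)a(xg)\overline{a(x'g)}\ll D^4M^2 .
\]
Each value of $\ell=\det(x,x')$ is taken $O(D^2R^2)$ times. Let $P$ be a small power of $Y$. The pairs with $|\ell|<R^2/P$ contribute $\ll D^CM^4/P$.

For the other pairs, $g\mapsto(xg,x'g)$ is a bijection onto a lattice $\{(v,v'):v'\equiv\lambda v\ (\ell)\}$ with $\lambda$ a unit mod $\ell$. Detect this congruence with characters, and expand $F$ by Fourier inversion. This gives
\[
Z(x,x')\ll\ell^{-2}\sum_{\ell\zeta=0}a^*(\zeta)^2,\qquad a^*(\zeta)=\max_{|\xi|\ll R/\sqrt M}|\hat a(\zeta+\xi)| .
\]
The $\zeta$ which occur have order $O(D^2R^2)$, so the maximizing points are $\gg(DR)^{-4}\geq1/V$ apart. The large sieve gives $\sum a^*(\zeta)^2\ll V^4$. Using Lemma \ref{u2} for orders up to $P^3$, we find
\[
\sum_{|\ell|\geq R^2/P}|Z(x,x')|\ll D^4P^2\sum_\zeta\frac{a^*(\zeta)^2}{\operatorname{ord}\zeta}\ll D^4P^2V^4\bigl(P^6Y^{-c}+P^{-3}\bigr).
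\]
Since $V^4=M^2R^4$, this case is complete.

Now let $R>M^{1/50}$, so that $j\geq1$. Then $a(v)=\sigma(v)\phi(v/V)$ for a step function $\phi$ on $O(Y^C)$ convex polygons. If $x$ is primitive, a prime dividing $xg$ divides $\det g$. So inclusion--exclusion and (T1) give
\[
\langle g,g'\rangle=\mathfrak S(g,g')\int\phi(yg/\sqrt M)\,\phi(yg'/\sqrt M)\,dy+O(Y^CR^{-1/2})
\]
with a density $\mathfrak S$ independent of $V$. We may therefore change $V$ so that $R=M^{1/50}$, at a cost of $O(1/Y)$ in each $\langle g,g'\rangle$. By Lemmas \ref{bal}(b) and \ref{u2}, the argument of the first case applies to the dilated function.
\end{proof}

\subsection*{Quadratic phases}
Put $\|u\|_{U^3}^8=\sum_{w,y_1,y_2,y_3}\Delta_{y_1}\Delta_{y_2}\Delta_{y_3}u(w)$. For a bounded function supported on $|w|\ll Z$, the trivial bound is $\|u\|_{U^3}\ll Z$.

\begin{myprop}\label{u3}
There are absolute constants $\vartheta>0$ and $C_0$ such that, if $V_0=Y^{s-2+\vartheta}$ and $r=s-C_0$, then for every piece the function $u=a*b_{j+2}*\cdots*b_s$ satisfies $\|u\|_{U^3}\ll Y^{-c}V_s$. The constant $c$ does not depend on $s$.
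\end{myprop}
\begin{proof}
In this proof $G=Y^{s-j-1}$, the variable $\g$ runs over the family given by $b_{j+2},\dots,b_s$, and $Z=VG=V_s$. Put $\rho=Y^{-\vartheta/2}$, so that $V/G\geq\rho^{-2}$. If $j=0$, then $V/G\lesssim1$.

If $j\geq1$, we remove the factor $\sigma$ from $a$. This is allowed, since \eqref{trunc} gives $\|\sigma u\|_{U^3}\ll D\|u\|_{U^3}+D^{-1/8}Z^{1+o(1)}$ for any $D$. Then $a$ is a step function, and for $C_0$ large,
\begin{equation}\label{bv}
\sum_v|a(v+y)-a(v)|\ll|y|G^{1/2}V\qquad(j\geq1).
\end{equation}

Van der Corput's inequality and Parseval's identity bound $\|u\|_{U^3}^8$ by $O(Z^4)$ times the average of $\|\widehat{\Delta_{(0,t_1-t_2)}u}\|_\infty^2$ over $1\leq t_1,t_2\leq\rho V/G$. So it suffices to show that $\widehat{\Delta_{(0,t)}u}(\xi)\ll\rho Z^2$ whenever $\rho^2V/G\leq t\leq\rho V/G$.

Write $\g=\left(\begin{smallmatrix}p&n\\p'&n'\end{smallmatrix}\right)$ and $k=(0,1)\g^{-1}=(-p',p)$. Only $O(\rho Z^2)$ points lie within $t$ of the boundary of a cone. Hence
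\[
\widehat{\Delta_{(0,t)}u}(\xi)=\sum_\g\widehat{\Delta_{tk}a}(\g\xi)+O(\rho Z^2).
\]
If our bound fails, there are therefore $\gtrsim G^2$ matrices $\g$, with distinct $k$, such that
\begin{equation}\label{large}
|\widehat{\Delta_{tk}a}(\g\xi)|\gg\rho V^2 .
\end{equation}
Call a real number $x$ \emph{major} if $\|qx\|\lesssim1/Z$ for some $1\leq q\lesssim1$. We show that $\xi_2$ and $\xi_1$ are major, and then reach a contradiction.

\emph{Step 1: $\xi_2$ is major.} We follow Gowers's argument with additive quadruples \cite{Go98}. Write $\g_k$ for the matrix with given $k$. Sum \eqref{large} over $k$ with suitable phases, and apply Cauchy--Schwarz in $v$. After a shift of $v$ we get
\[
\sum_l\sum_{|v|\ll V}\Bigl|\sum_kc_{k,l}\,e\bigl(v(\g_{k+l}-\g_k)\xi\bigr)\Bigr|\gtrsim G^4V^2,\qquad|c_{k,l}|\leq1 .
\]
Apply Cauchy--Schwarz again, majorizing the range of each coordinate of $v$ by a tent function $F$ with $0\leq\hat F\ll V$. The terms in $\xi_1$ cancel, leaving
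\[
\sum_{k_1+k_4=k_2+k_3}\hat F\bigl((n'_1-n'_2-n'_3+n'_4)\xi_2\bigr)\gtrsim G^6V .
\]
By positivity we may extend the sum to all $p'\asymp G$ and $0<p,n'\leq BG$ with $pn'\equiv1\ (p')$. Let $S(x_1,x_2,x)$ be the sum of $e(px_1+p'x_2+n'x)$ over these triples. Then
\[
\sum_hF(h)\iint|S(x_1,x_2,h\xi_2)|^4dx_1dx_2\gtrsim G^6V,\qquad\iint|S|^2dx_1dx_2\ll G^2 .
\]
So for $\gtrsim V$ integers $h\ll V$, the point $x=h\xi_2$ has $\sup_{x_1,x_2}|S|\gtrsim G^2$. Completion and Weil's bound give
\[
S\ll G^{1+o(1)}\sum_{p'\asymp G}\ \sum_{l\ (p')}\frac{((l,p')/p')^{1/2}}{1+G\|x-l/p'\|}.
\]
Hence each such $h$ has $\|qh\xi_2\|\lesssim1/G$ for some $q\lesssim1$. Fix a popular $q$ and apply (T2).

\emph{Step 2: $\|qt\xi_1\|\lesssim G^{-2}$ for some $q\lesssim1$.} By Step 1, the points $\xi_2(n,n')^t$ lie in $\lesssim1$ balls of radius $\rho^2/V$. So there is a single $\zeta$ such that, for $\gtrsim G^2$ vectors $k$,
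\begin{equation}\label{large2}
\Bigl|\sum_v\Delta_{tk}a(v)\,e\bigl(-v\zeta-\xi_1\det(v,k)\bigr)\Bigr|\gg\rho V^2 .
\end{equation}
For some class $v_0$ mod $t$, the function $a_1(x)=a(v_0+tx)$, which is supported on $|x|\lesssim G$, then satisfies
\[
\sum_{k\in\Z^2}\Bigl|\sum_x\Delta_ka_1(x)\,e\bigl(-tx\zeta-t\xi_1\det(x,k)\bigr)\Bigr|^2\gtrsim G^6 .
\]
Now we use the symmetry argument of Green and Tao \cite{GT08a}. Expand the square with variables $x,y$, substitute $k=l-x-y$, and fix $l$. We obtain bounded functions $f_1,f_2$ with
\[
\Bigl|\sum_{|x|,|y|\lesssim G}f_1(x)f_2(y)e\bigl(2t\xi_1\det(x,y)\bigr)\Bigr|\gtrsim G^4 .
\]
By Cauchy--Schwarz, $\|2ht\xi_1\|\lesssim1/G$ for $\gtrsim G$ integers $|h|\lesssim G$. Apply (T2).

\emph{Step 3: $\xi_1$ is major.} If $j=0$, then $t\lesssim1$ and $Z\lesssim G^2$, so this is Step 2. If $j\geq1$, then \eqref{bv} and \eqref{large2} force $\|\zeta_1+p\xi_1\|\lesssim G^{1/2}/V$ for $\gtrsim G$ values of $p$. By (T2), $\|q'\xi_1\|\lesssim G^{-1/2}/V$ for some $q'\lesssim1$. Thus $qt\|q'\xi_1\|<1/2$, and so
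\[
qt\|q'\xi_1\|=\|qq't\xi_1\|\lesssim G^{-2}.
\]
Since $t\gtrsim V/G$, the claim follows.

\emph{Step 4.} All the points $\g\xi$ now lie in $\lesssim1$ balls of radius $\rho^2/V$. So there is a single $\zeta'$ with $|\widehat{\Delta_{tk}a}(\zeta')|\gg\rho V^2$ for $\gtrsim G^2$ vectors $k$. If $j\geq1$, then by \eqref{bv} this persists when $tk$ is moved by any element of $[0,t)^2$. In both cases $\sum_y|\widehat{\Delta_ya}(\zeta')|^2\gtrsim V^6$. But Lemma \ref{u2} gives
\[
\sum_y|\widehat{\Delta_ya}(\zeta')|^2=\int|\hat a(x)|^2|\hat a(x+\zeta')|^2dx\ll Y^{-c}V^6 .
\]
This is a contradiction when $\vartheta$ is small.
\end{proof}

\section{Estimating $\E$}
Let $E$ be a piece. By Lemma \ref{u2}, Fourier inversion for $\Upsilon$, and \eqref{sizes}, we have $\sum E\Upsilon\ll N^\delta(V_0Y^3)^{2\kappa}Y^{-c}$. Thus
\begin{equation}\label{split}
\E(E)\ll\E'(E)+N^\delta(V_0Y^3)^{2\kappa}Y^{-c},\qquad\E'(E)=\sum_{Q<|m|^2\leq2Q}\Bigl|\sum_{m\mid w}E(w)\Upsilon(w)\Bigr| .
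\end{equation}
Let $\mathcal S_M(E)$ be the supremum of
\[
\Bigl|\sum_{|m|^2\asymp M}\sum_n\lambda_m\lambda'_nE(nm)\Bigr|
\]
over coefficients bounded by $1$. Since $E$ is supported on primitive vectors, Mellin inversion for $\Upsilon_0$ gives $\E'(E)\ll\mathcal S_M(E)$, both for $M=Q$ and for $M=L$.

\subsection*{A bipartite graph}
Let $|m|^2\asymp M$, and let $\g$ run over a family of size $G$. Divide the circle into $\lceil G^2\rceil$ equal arcs $I$. Put $\|n\|_I=\max(|n_\parallel|/G,\,G|n_\perp|)$, where the components are taken along and across the central direction of $I$. Let $\g_I\in SL(2,\Z)$ have as its rows a reduced basis for this norm.

Call $I$ \emph{regular} if $\|n\|_I\geq1/D$ for all nonzero $n\in\Z^2$. The rows of $\g_I$ then have $\|\cdot\|_I\ll D$. A vector $n$ can spoil regularity only if $|n|\ll G/D$, and it then spoils $O(G/(D|n|))$ arcs. So there are $O(G^2/D^2)$ irregular arcs.

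To a pair $(m,\g)$ attach the arc $I$ containing the direction of $(1,1)\g m^{-1}$, and the integer matrix
\[
g=\g_I\,m\,\g^{-1}.
\]
Thus $n=x\g_I$ has $nm=(xg)\g$. The map $v\mapsto v\g m^{-1}$ has determinant $\asymp1/M$ and sends both standard basis vectors to vectors with $\|\cdot\|_I\ll M^{-1/2}$. It follows that $|xg|\asymp\sqrt M\|x\g_I\|_I$. In particular $g\in\mathcal G$ when $I$ is regular.

A given $(I,m)$ arises from $O(1)$ matrices $\g$, so only $O(MG^2/D^2)$ pairs have an irregular arc. For regular $I$, let $\mathbf A(I,g)$ be the number of pairs giving $(I,g)$, and put $d(g)=\sum_I\mathbf A(I,g)$. Each row of $\mathbf A$ has sum $O(M)$.

\begin{mylem}\label{codeg}
The entries of $\mathbf A\mathbf A^t$ are at most $N^{o(1)}$, apart from $O(D^2G^2)$ entries which are at most $MN^{o(1)}$. Consequently $\sum_gd(g)^2\ll N^{o(1)}(G^4+D^2G^2M)$.
\end{mylem}
\begin{proof}
Suppose that $\g_Im\g^{-1}=\g_{I'}m'\g'^{-1}$. Then $|m|=|m'|$, so $m$ determines $m',\g,\g'$ up to $N^{o(1)}$ choices. Write $h=\g_{I'}^{-1}\g_I$ as the map $w\mapsto(h_1w+h_2\bar w)/2$, with $h_1,h_2\in\Z[i]$ and $h_1\neq0$.

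The matrix $m'^{-1}hm$ is integral, so $h_1m/m'$ and $h_2m/\overline{m'}$ are Gaussian integers. Their product is $h_1h_2m/\bar m$. Since $m$ is primitive, $\bar m$ divides $(1+i)h_1h_2$. This leaves $N^{o(1)}$ choices of $m$ unless $h_2=0$.

If $h_2=0$, then $h$ is a unit, so $\g_{I'}$ is one of four matrices. Its longer row has length $\gg G/D$ and transverse component $\ll D/G$. This leaves $O(D^2)$ choices of $I'$.
\end{proof}

\subsection*{Away from the square root}
\begin{myprop}\label{bil}
If $V_0=\sqrt M\geq Y^C$ and $G_*^2\geq MY$, then $\mathcal S_M(E)\ll H_jN^{1+o(1)}Y^{-c}$.
\end{myprop}
\begin{proof}
Use \eqref{piece}, and note that $R^2MG^2=N$. By (T1) each pair $(m,\g)$ contributes $O(R^2)$ to $\mathcal S_M(a*b)$, so irregular arcs contribute $O(N/D^2)$.

Define vectors of norm $O(1)$ in $\ell^2(\Z^2)$ by
\[
a_g(x)=R^{-1}a(xg),\qquad u_I(x)=R^{-1}\overline{\lambda'_{x\g_I}}\,1_{\{\|x\g_I\|_I\leq BR\}}.
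\]
The regular arcs contribute at most
\[
R^2\sum_{I,g}\mathbf A(I,g)|\langle u_I,a_g\rangle|\ll R^2(MG^2)^{1/2}\Sigma^{1/2},\qquad\Sigma=\sum_{I,g}\mathbf A(I,g)|\langle u_I,a_g\rangle|^2 .
\]
Let $\mathbf u=(u_I\otimes\bar u_I)_I$ and $\mathbf a=(a_g\otimes\bar a_g)_{g\in\mathcal G}$. Then
\[
\Sigma=\langle\mathbf u,\mathbf A\mathbf a\rangle\leq\|\mathbf u\|\,\|\mathbf a\|^{1/2}\|\mathbf A^t\mathbf A\mathbf a\|^{1/2},\qquad\|\mathbf u\|\ll G,\quad\|\mathbf a\|\ll D^2M .
\]
All terms in the next sum are non-negative, so Lemma \ref{codeg} gives
\begin{align*}
\|\mathbf A^t\mathbf A\mathbf a\|^2&=\sum_{I,I'}\mathbf A\mathbf A^t(I,I')\sum_{g,g'}\mathbf A(I,g)\mathbf A(I',g')|\langle g,g'\rangle|^2\\
&\ll N^{o(1)}\Bigl(\sum_{g,g'}d(g)d(g')|\langle g,g'\rangle|^2+D^2G^2M^3\Bigr).
\end{align*}
By Cauchy--Schwarz and Lemmas \ref{box} and \ref{codeg}, this is $\ll N^{o(1)}D^CY^{-c}G^4M^2$. Hence $\Sigma\ll N^{o(1)}D^CY^{-c}MG^2$. Take $D$ to be a small power of $Y$.
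\end{proof}

\subsection*{Near the square root}
\begin{myprop}\label{mid}
There is an absolute $c_2>0$ with the following property. Take parameters as in Proposition \ref{u3}, and put $R=Y^{c_2}$. If $V_s=R\sqrt Q$ and $Q^2\leq NR$, then $\E'(E)\ll H_jN^{1+o(1)}Y^{-c}$.
\end{myprop}
\begin{proof}
Write $E=H_j\,u*b_*$ and $G=G_*$. Expand $v\mapsto\Upsilon(v\g)$, smoothly cut off to $|v|\ll V_s$, in a Fourier series of period $BV_s$. The coefficients decay rapidly, uniformly in $\g$, and linear phases do not change $\|u\|_{U^3}$. So it suffices to bound
\[
\sum_{m,\g}\Bigl|\sum_nu(nm\g^{-1})\Bigr| .
\]
Use the graph with $M=Q$ and $D\leq R$. Irregular arcs contribute $O(N/D^2)$. The rest is $\sum_gd(g)|Z(g)|$, where $Z(g)=\sum_xu(xg)$ and $x$ runs over primitive vectors with $|x|\ll DR$.

Expand $\sum|Z(g)|^4$, with $g$ in a box of side $O(D\sqrt Q)$ containing $\mathcal G$. The quadruples $x_1,\dots,x_4$ which pair off up to sign contribute $O(D^8R^4Q^2)$. In any other quadruple, some $x_i$ is parallel to none of the rest. We may then work modulo a prime of size $BD^2V_s$. Expand the indicator function of the box in characters, and absorb these into two of the factors $u(x_ig)$. Three applications of Cauchy--Schwarz (the generalized von Neumann inequality) bound the sum over $g$ by $N^{o(1)}R^CQ^2\|u\|_{U^3}/V_s$. For small $c_2$, Proposition \ref{u3} therefore gives $\sum|Z(g)|^4\ll D^8R^4Q^2$.

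By H\"older's inequality and Lemma \ref{codeg},
\[
\sum_gd(g)|Z(g)|\leq\Bigl(\sum d\Bigr)^{1/2}\Bigl(\sum d^2\Bigr)^{1/4}\Bigl(\sum|Z|^4\Bigr)^{1/4}\ll N^{1+o(1)}\frac{D^C}{R}\Bigl(1+\frac Q{G^2}\Bigr)^{1/4}.
\]
Here $Q/G^2=Q^2R^2/N\leq R^3$. Take $D$ to be a small power of $R$.
\end{proof}

\subsection*{The largest moduli}
The last two bounds save a power of $Y$ from $N$, whereas we need a saving from $N^\delta$. When $L$ is close to $N^\kappa$, $Y$ is too small to make up the difference. The next theorem recovers it.

Let $\nu$ be a primitive Gaussian integer, and put $\Delta=|\nu|^2$. Two members $\g,\g'$ of a family are \emph{linked} if $\CC\g\nu$ meets $\CC\g'$. Their \emph{state} is $h=\g\nu\g'^{-1}$. This is a primitive integer matrix of determinant $\Delta$, and $\|h\|\ll\sqrt\Delta$ because the two cones overlap and have comparable shapes. By (T4) there are $\ll\Delta^{1+o(1)}$ states.

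\begin{mythm}\label{inter}
There is an absolute $C_2$ with the following property. Let $\kappa<c$, and let $\Delta$ be large in terms of $\Or$. In a family of size $G\geq\Delta^{C_2}$ whose cones meet $A$, the number of linked pairs with any given state is
\[
\ll\Delta^{C\kappa-1}G^{2-4\kappa+C\kappa^2}.
\]
\end{mythm}
\begin{proof}
Let $J$ be a small power of $\Delta$, so that (T4) applies with $K=J^2$. Choose an absolute integer $\ell$ so that (T3) applies with $J^\ell$. Let $\mathcal N_i$ be the number of linked pairs in $\W_{J^i}(A)$.

A linked pair at a finer scale has the form $(\w\g,\w'\g')$, where $(\g,\g')$ is a linked pair in $\W_{J^i}(A)$. If the states are $h$ for the coarser pair and $h'$ for the finer one, then $h'=\w h\w'^{-1}$. Given $h$ and $h'$, the matrix $\w$ determines $\w'$ and lies in one coset of a conjugate of $\G_0(\Delta)$. So by (T3), at any scale $G\geq J^{i+\ell}$ each state occurs
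\begin{equation}\label{mix}
\ll\mathcal N_i\,(G/J^i)^2\Delta^{-1}
\end{equation}
times. It remains to show that $\mathcal N_i\ll\Delta^{C\kappa}J^{i(2-4\kappa+C\kappa^2)}$, since we can then apply \eqref{mix} with the largest allowed $i$.

For $h$ in a fixed compact subset of $SL(2,\R)$, let $n(h)$ count the pairs $\w,\w'\in\Omega$ of norm $\asymp J$ for which $\CC\w h$ meets $\CC\w'$. Always $n(h)\ll K$. Put $K_0=J^{5\kappa(\ell+1)}\leq K$, and call $h$ \emph{heavy} if $n(h)>BK_0^\kappa K^{1-2\kappa}$, with $B$ large. We claim that
\begin{equation}\label{heavy}
\text{the $1/K$-neighborhood of the heavy set has Haar measure }O(1/K_0).
\end{equation}

The argument is modeled on Mattila's intersection theorem \cite{M84}. Use the coordinate $v_2/(v_1+v_2)$ on the projective line. Let $\mu$ put mass $K^{-\delta}$ at the direction of $(1,1)\w$, for each $\w$ above. Let $\mu_h$ be its image under $h$, restricted to $[-2,3]$. By Lemma \ref{code}, both measures give mass $O(x^\delta)$ to intervals of length $x\geq1/K$. Hence
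\begin{equation}\label{frost}
\int_{|\xi|\leq U}\bigl(|\hat\mu|^2+|\hat\mu_h|^2\bigr)d\xi\ll U^\kappa\qquad(1\leq U\ll K).
\end{equation}
Let $h'$ be within $1/K$ of the map $h$ followed by $x\mapsto\lambda x+\tau$, where $(\lambda,\tau)$ lies in a small fixed neighborhood of $(1,0)$. Majorizing by a Fej\'er kernel gives
\[
n(h')\ll K^{1-2\kappa}\int F(\xi/K)\,\hat\mu_h(\lambda\xi)\,\overline{\hat\mu(\xi)}\,e(-\tau\xi)\,d\xi
\]
for a fixed tent function $F$. By \eqref{frost}, the range $|\xi|\leq K_0$ contributes $O(K_0^\kappa)$ to the integral. By Plancherel's theorem in $\tau$ and \eqref{frost}, the mean square of the rest over $(\lambda,\tau)$ is
\[
\ll\int_{K_0<|\xi|\ll K}|\xi|^{\kappa-1}|\hat\mu(\xi)|^2d\xi\ll K_0^{2\kappa-1}.
\]
So the rest exceeds $K_0^\kappa$ only on a set of $(\lambda,\tau)$ of measure $O(1/K_0)$. Integrating over $h$ and using the invariance of Haar measure proves \eqref{heavy}.

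By \eqref{heavy} and (T4), only $\ll\Delta^{1+o(1)}/K_0$ states are heavy after division by $\sqrt\Delta$. A linked pair with state $h$ has at most $n(h/\sqrt\Delta)$ linked descendants at the next scale. Counting the pairs with a heavy state by \eqref{mix}, we get for $i\geq\ell$
\[
\mathcal N_{i+1}\ll K_0^\kappa J^{2-4\kappa}\mathcal N_i+\Delta^{o(1)}K_0^{-1}J^{2(\ell+1)}\mathcal N_{i-\ell}.
\]
Put $x_i=\mathcal N_iJ^{-i(2-4\kappa)}$. For large $\Delta$ we obtain $x_{i+1}\leq K_0^{2\kappa}\max(x_i,x_{i-\ell})$. Trivially $x_i\ll J^{4\kappa\ell}$ for $i\leq\ell$. Since $K_0^{2\kappa}\leq J^{C\kappa^2}$, induction finishes the proof.
\end{proof}

\begin{myprop}\label{top}
If $\kappa<c$, $M\geq N^{\kappa+\epsilon}$, $V_0=\sqrt M\geq Y^C$ and $G_*\geq M^{3C_2}$, then
\[
\mathcal S_M(E)\ll N^{\delta+o(1)}\bigl(N^{-\epsilon/4}+M^{C\kappa}Y^{-c}\bigr).
\]
\end{myprop}
\begin{proof}
By Cauchy--Schwarz,
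\begin{equation}\label{disp}
\mathcal S_M(E)^2\ll\frac NM\sum_{m,m'}|S(m,m')|,\qquad S(m,m')=\sum_nE(nm)\overline{E(nm')}.
\end{equation}
Write $m=dm_1$ and $m'=dm_1'$ with $m_1,m_1'$ coprime. Each $m$ has $\ll N^{\epsilon/2+o(1)}$ partners with $|m_1|^2\ll N^{\epsilon/2}$. By \eqref{sizes} and the divisor bound, these pairs contribute $\ll N^{\delta+\epsilon/2+o(1)}$ to the sum, and hence $\ll N^{2\delta-\epsilon/2+o(1)}$ to \eqref{disp}.

For the remaining pairs, $\nu=\bar m_1m_1'$ is primitive, and $\Delta\asymp M^2/|d|^4$ is large. Insert \eqref{piece} in $S(m,m')$. Only linked pairs $\g,\g'$ contribute, and each contributes $H_j^2R^2\langle g,g'\rangle$. Here $g$ is a positively oriented reduced basis of $\Z^2m\g^{-1}$, and $g'=g\g m^{-1}m'\g'^{-1}$. These matrices are integral, with determinants $|m|^2$ and $|m'|^2$. The matrix $g^{-1}g'$ is bounded, and it is a positive multiple of the state.

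Call a pair $(g,g')$ of this shape \emph{bad} if $\|g\|>D\sqrt M$ or $|\langle g,g'\rangle|>1/D$. If the rows of $g$ have lengths $\asymp\sqrt M/U$ and $\asymp\sqrt MU$, then there are $O(M^2/U^2)$ choices for $g$ and $O(M^2)$ for $g'$. Together with Lemma \ref{box}, this shows that there are $O(M^4/D)$ bad pairs when $D$ is a small power of $Y$. Let $B(q,q')$ be the number of them with determinants $q$ and $q'$.

Since $N^\kappa\leq M$, we have $G^{C\kappa^2}\leq M^{C\kappa}$. By \eqref{sizes}, $H_j^2R^2G^{2-4\kappa}\ll N^{1-2\kappa}M^{C\kappa-1}$. So Theorem \ref{inter} gives
\[
S(m,m')\ll N^{1-2\kappa+o(1)}M^{C\kappa-1}\min\Bigl(1,\ \frac1D+\frac{|d|^4B(|m|^2,|m'|^2)}{M^2}\Bigr).
\]
There are $O(M^2D^{-1/3})$ pairs with $|d|^2>D^{1/3}$. Over the other pairs, the minimum sums to $\ll N^{o(1)}M^2D^{-1/3}$. The contribution to \eqref{disp} is therefore $\ll N^{2\delta+o(1)}M^{C\kappa}D^{-1/3}$.
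\end{proof}

\section{Conclusion}
\begin{proof}[Proof of Theorem \ref{smooth}]
We treat four ranges of $Q$. The exponents $c,C,c_i,C_i$ below are absolute, and $\delta_0$ is chosen last.

\textbf{Small moduli.} By \eqref{equi} and partial summation, $\E(1_A)\ll Q^4N^{1-c}$. This is $\ll N^{1-c/2}$ for $Q\leq N^{c_3}$, if $c_3$ is small.

In the other ranges we use \eqref{dec}, bounding $\E(\sigma\Phi)$ by Proposition \ref{model} and $\E(E)$ by \eqref{split}.

\textbf{Moduli near $\sqrt N$.} Fix a large absolute $s$. Take $V_0$ and $r$ as in Proposition \ref{u3}, and define $Y$ by $V_s=Y^{c_2}\sqrt Q$. Suppose that $N^{1/2-c_4}\leq Q\leq N^{1/2+c_4}$, with $c_4$ so small that $Y^{-c_2}\leq Q^2/N\leq Y^{c_2}$. Then Proposition \ref{mid} applies. Also $(T/V_r)^2\leq Y^C\min(Q,L)$ with $C$ independent of $s$. So Proposition \ref{model}, with $C_1=2$, saves a factor $Y$ once $s$ is large. In total $\E(1_A)\ll N^{1-c+C\kappa}$.

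\textbf{Intermediate moduli.} Suppose that $M=\min(Q,L)$ lies in $[N^{c_3},N^{1/2-c_4}]$. Let $Y$ be a sufficiently small absolute power of $N$, and let $V_0=\sqrt M$. Choose $s\geq1$ with $MY\leq G_*^2<MY^3$, and put $r=s-1$. Then $(T/V_r)^2\leq MY^5$. Propositions \ref{model} and \ref{bil} again give $\E(1_A)\ll N^{1-c+C\kappa}$.

\textbf{The largest moduli.} Suppose that $M=L$ lies in $[N^{\kappa+\epsilon},N^{c_3}]$, where $c_3$ has been taken small in terms of $C_2$. Let $Y$ be a sufficiently small absolute power of $M$, and let $V_0=\sqrt M$. Choose $s\geq1$ with $M^{3C_2}\leq G_*<M^{3C_2}Y$, and put $r=s-1$. Then $s\ll1/\kappa$, and
\[
(T/V_r)^2\leq L^{6C_2+1}\leq Q,\qquad H_rN\ll N^\delta M^{C\kappa}.
\]
Propositions \ref{model} and \ref{top} give
\[
\E(1_A)\ll N^{\delta+o(1)}\bigl(N^{-\epsilon/4}+M^{C\kappa-c}\bigr).
\]

Once $\kappa$ is below an absolute constant, all four bounds are $O(N^{\delta-\eta})$.
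\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplication by $i$ preserves divisibility and carries $\Or$ to an orbit of a conjugate group. So Theorem \ref{smooth} applies in all four quadrants.

Let $\eta'>0$ be small. By \eqref{count}, there are $O(N^{\delta-\eta''})$ points of $\Or$ whose hypotenuse is within $N^{1-\eta'}$ of $0$ or of $N$, for some $\eta''>0$. By the divisor bound, we may change the weights of these points freely. We can thus replace the condition $|w|^2\leq N$ by a sum of $O(\log N)$ weights $\Upsilon$, at scales $T^2\gg N^{1-\eta'}$ and with $\|\Upsilon_0\|_{C^k}\ll N^{k\eta'}$. Apply Theorem \ref{smooth} with $\epsilon/2$, sum over dyadic $Q$, and use
\[
\beta(q)=\frac14\sum_{|m|^2=q}\langle\sigma1_{m\Z[i]}\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Take $N=P^{1/\delta+\epsilon}$. Each prime $p\equiv1\ (4)$ in $(P,2P]$ with $|\mathcal A_p|=0$ contributes $\gg\chi/P$ to the sum in Theorem \ref{main}. So there are $O(P^{1-\eta})$ such primes. In the other direction, the hypotenuses below $(2P)^{1/\delta-\epsilon}$ have only $P^{1-\delta\epsilon+o(1)}$ prime factors altogether.

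(b) Pass to a $\G(\B)$-orbit whose hypotenuses are coprime to $\B$. There $\beta$ is multiplicative and the sieve is linear. Richert's weighted sieve \cite[Theorem 9.3]{HR74} produces two prime factors from any exponent of distribution above $6/11$. Hypotenuses divisible by $p^2$ for some $p>N^{1/10}$ account for only $O(N^{9/10})$ points. So $\gg N^\delta/\log N$ points of $\Or$ have a hypotenuse at most $N$ with at most two prime factors. A curve contains $O(\sqrt N)$ of these points, so they are Zariski dense.
\end{proof}

\end{document}
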